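# Linear hashing: an n^{2/7+ε} upper bound, and lower bounds for sparse tables

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $[u]=\{0,\dots,u-1\}$ and $\ell=\log\log n$. For a prime $p>u$, *linear hashing* maps $[u]$ to $m$ bins by
$$h_{a,b}(x)=((ax+b)\bmod p)\bmod m,$$
with $a,b$ uniform in $\mathbb F_p$. *Real linear hashing* is $x\mapsto\lfloor m\{\theta x\}\rfloor$, with $\theta$ uniform in $[0,1)$. We study the maximum load on a worst-case set of $n$ keys.

### Previous results for $m=n$

**Lower bounds.** Bakshi, Conway, Komlós, Kuszmaul and Westover [1] found a key set with load $\exp(\Omega(\log n/\ell))$ for every seed. Independently, Zamir [2] obtained expected load $\exp((\frac{\log2}{3}-o(1))\log n/\ell)$. Both use the arithmetic Kakeya sets of Green and Ruzsa [3].

**Upper bounds.** Konyagin, Ruzsa and Schlag [4] proved $n^{1/3+o(1)}$ for real hashing. Knudsen [5] proved $O((n\log n)^{1/3})$ for linear hashing.

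### New results

The first theorem extends the main theorem of [1], which is the case $k=1$.

**Theorem 1.** Let $n$ be large, let $1\le k\le \ell/(4\log\ell)$ be an integer, and put $u=\lceil n^{1+k/(20\ell)}\rceil=n^{1+o(1)}$. There is an $n$-element set $X\subseteq[u]$ such that, for every $m\le n^{1+k/(100\ell)}$, every prime $p>u$ and every seed, the maximum load is at least
$$\exp\big(\log n/(300\ell)^k\big).$$
The same holds for real hashing.

Thus, for any constant $A$, the load is $\exp(\log n/\ell^{O_A(1)})$ even with $n^{1+A/\ell}$ bins. For large $A$, the Green–Ruzsa sets and their Cartesian powers give only $\exp((\log n)^{O(1/A)})$ there. Letting $k$ grow gives load $\exp((\log n)^{1-\varepsilon})$ with $n^{1+c_\varepsilon/\log\log\log n}$ bins.

The second theorem improves the exponent $1/3$.

**Theorem 2.** For every $\varepsilon>0$ there is $C$ such that, for every set of $n$ keys hashed into $n$ bins, the expected maximum load is at most $Cn^{2/7+\varepsilon}$ in each of these settings:

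1. linear hashing with $p\ge n^C$ and arbitrary keys in $\mathbb F_p$;
2. linear hashing with keys in $[u]$ and $p\ge nu$;
3. real hashing with arbitrary integer keys.

To my knowledge this is the first power saving over [4] and [5]. Part 2 covers the whole range $p>n^2u$ of the upper bound in [1].

**What is not improved.** At exactly $m=n$, Theorem 1 does not beat the lower bounds of [1, 2]. Its gain is in the number of bins allowed, and the gap at $m=n$ is narrowed from above. Also, Knudsen's bound holds for all primes, whereas Theorem 2 says nothing when $p<\min(nu,n^C)$.

**Tools.** We use the prime number theorem, the divisor bound $\tau(N)=N^{o(1)}$, and basic properties of Shannon entropy. We also use the Szemerédi–Trotter theorem [6]: given $L$ points in $\mathbb R^2$ and $k\ge2$, there are $O(L^2/k^3+L/k)$ lines containing at least $k$ of them.

## 2. Proof of Theorem 1

Green and Ruzsa gain a constant factor for each prime $q$, because $d^2+jd$ takes only about half of the values modulo $q$. We run their idea in a polynomial ring, where each prime can be used once for every point of a large grid.

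**Parameters.** Put
$$\gamma=\frac{k}{100\ell},\quad \Delta=\Big\lfloor(\tfrac12\log n)^{1/k}\Big\rfloor,\quad \delta=\Big\lfloor\frac{\gamma\Delta}{k}\Big\rfloor,\quad H=\lceil e^{\gamma\Delta}\rceil,$$
and $R=\Delta^{k-1}$, $R'=(\Delta+\delta)^{k-1}$. Then $\gamma=o(1)$, $\Delta\ge\ell^3$, $\Delta^k=(\frac12+o(1))\log n$ and $R'\le e^\gamma R$.

Let $Q$ be the product of the primes in $(\Delta,2\Delta]$, so $\log Q=(1+o(1))\Delta$. Since $\log\Delta\le\ell/k$, there are at least $90\gamma\Delta$ such primes.

Let $B$ be the least multiple of $Q$ with $B^R\ge n^{1+2\gamma}$. Since $Q\le n^{1/R}$, we have $B\le2n^{(1+2\gamma)/R}$. Put $T=4\delta^{k-1}HB$. Using $\delta^{k-1}\le e^\ell$ and $R\ell=o(\gamma\log n)$, we get
$$H^R=n^{\gamma/2+o(\gamma)},\qquad T^R=n^{1+5\gamma/2+o(\gamma)},\qquad T^{R'}\le n^{1+4\gamma}.$$

**The set.** Work in $\mathbb Z[z_1,\dots,z_{k-1}]$, where "degree" means degree in each variable.

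- Let $V$ consist of the polynomials of degree $<\Delta$ with coefficients in $[B]$.
- Let $J$ consist of the polynomials of degree $<\delta$ with coefficients in $[H]$.

Lagrange interpolation on the grid $G=[\Delta]^{k-1}$ is valid modulo $Q$. So for each $d\in V-V$ there is a polynomial $x_d$ of degree $<\Delta$, with coefficients in $[Q]$, such that $x_d(z)\equiv d(z)^2\pmod Q$ for all $z\in G$. Define
$$A=\{x_d+jd:\ d\in V-V,\ j\in J\}.$$

This set lies in the box of polynomials of degree $<\Delta+\delta$ with coefficients in $[-T/2,T/2)$. Since $Q\mid T$, evaluation on $G$ maps the uniform distribution on this box to the uniform distribution on $(\mathbb Z/Q)^G$.

Fix $j$. For each $z\in G$ and each prime $q\mid Q$, the residue of $d(z)^2+j(z)d(z)$ has at most $(q+1)/2\le2q/3$ possible values. Summing over $j$,
$$|A|\le|J|\,T^{R'}(2/3)^{90\gamma\Delta R}\le n^{\gamma}\,n^{1+4\gamma}\,n^{-17\gamma}\le n .$$

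Let $\varphi$ be the ring homomorphism to $\mathbb Z$ with $\varphi(z_i)=T^{(\Delta+\delta)^{i-1}}$. It sends the monomials of degree $<\Delta+\delta$ to distinct powers $T^e$ with $e<R'$. Hence it is injective on $V$ and on $J$, and $|\varphi|<T^{R'}$ on $A$. Translate $\varphi(A)$ into $[u]$ and pad it to an $n$-element set $X$.

Note that $0\le\varphi(j)<n^\gamma$ for $j\in J$. For $k=1$ this follows from $H\le n^\gamma$. For $k\ge2$ it follows from
$$\varphi(j)<T^{\delta(\Delta+\delta)^{k-2}}\le(T^{R'})^{\gamma/k}.$$

**The load.** Let $\theta$ be real, and write $\|\cdot\|$ for distance to the nearest integer. By pigeonhole there is a nonzero $d\in V-V$ with
$$\|\theta\varphi(d)\|\le|V|^{-1}\le n^{-1-2\gamma}.$$
The $|J|$ integers $\varphi(x_d)+\varphi(j)\varphi(d)$ are distinct. Multiplication by $\theta$ sends the corresponding keys into an arc of length less than $n^{-1-\gamma}\le1/m$. So they occupy at most two bins of real hashing.

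For $h_{a,b}$, take $\theta=(am^{-1}\bmod p)/p$. Then $a\varphi(d)\equiv mg\pmod p$ for an integer $g$ with $|g|\le pn^{-1-2\gamma}$. On the same keys, $ax+b$ is congruent to $c+mg\varphi(j)$ for a fixed $c$. These integers lie in an interval of length less than $p$ and are congruent modulo $m$. So again the keys occupy at most two bins.

Finally,
$$\log|J|\ge\delta^{k-1}\gamma\Delta\ge(1+o(1))\log n/(200\ell)^k,$$
and the right side tends to infinity. Therefore $|J|/2\ge\exp(\log n/(300\ell)^k)$. ∎

## 3. Sets that meet many progressions

In Sections 3 and 4, $X\subseteq\mathbb F_p$ has $n$ elements, and we work along any sequence with
$$n\to\infty,\qquad \log p/\log n\to\infty. \tag{1}$$
Fix $0<\eta<1/100$. Implied constants may depend on $\eta$. The *height* of a reduced fraction $a/b$ is $\max(|a|,|b|)$.

The first lemma says that dilates $eI_e$ overlap little if no $I_e$ is concentrated on the multiples of an integer. Its proof is related to the cycle counting of Alon and Peres [7].

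**Lemma 3.** Let $E,Y\subseteq\mathbb F_p^*$ with $|Y|\le n$. For each $e\in E$, let $I_e$ be a nonempty set of nonzero integers of absolute value at most $n^{17}$, with $eI_e\subseteq Y$. Suppose that, for all $e$ and all $q\ge1$,
$$|\{i\in I_e:q\mid i\}|=O(q^{-\eta}|I_e|\log n).$$
Then $\sum_e|I_e|\le n^{o(1)}|Y|$, uniformly in these data.

*Proof.* Choose $(e,i)$ uniformly among pairs with $i\in I_e$, and put $y=ei$. Writing $\mathrm H$ for entropy,
$$\log\sum_e|I_e|=\mathrm H(y,i)\le\log|Y|+\mathrm H(i\mid y).$$
It suffices to show that $\mathrm H(i\mid y)=o(\log n)$.

Fix an integer $T\ge1$ and $\kappa>0$. Start a random walk at $y_0$, distributed as $y$. For $k=1,\dots,T$:

- draw $(e_k,a_k)$ from the law of $(e,i)$ conditioned on $ei=y_{k-1}$;
- draw $c_k$ uniformly from $I_{e_k}$, and set $y_k=e_kc_k$.

By induction, each of $(e_k,a_k)$ and $(e_k,c_k)$ has the law of $(e,i)$. In $\mathbb F_p$,
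$$\frac{y_{k-1}}{y_T}=\frac{a_k\cdots a_T}{c_k\cdots c_T}.$$
Since $p>2n^{34T}$ eventually, the left side determines the right side as a rational number. Let $\rho$ be its reduced numerator, and let $g=\gcd(a_k,c_k\cdots c_T)$. Then $a_k/g$ divides $\rho$.

Given $e_k$, the integer $a_k$ is uniform on $I_{e_k}$ and independent of $c_k,\dots,c_T$. A union bound over the divisors of $c_k\cdots c_T$ gives
$$\Pr[g>n^\kappa]\le n^{-\eta\kappa+o(1)}=o(1).$$
So with probability $1-o(1)$, $a_k$ lies in a list of $n^{\kappa+o(1)}$ integers determined by $(y_{k-1},y_T)$. Since always $|a_k|\le n^{17}$,
$$\mathrm H(a_k\mid y_{k-1},y_T)\le(\kappa+o(1))\log n.$$

Let $P_k$ be the history before step $k$. Then $\mathrm H(a_k\mid P_k)=\mathrm H(i\mid y)$. The chain rule for mutual information gives
$$\log n\ge \mathrm H(y_T)\ge\sum_{k=1}^T \mathrm I(a_k;y_T\mid P_k)\ge T\big(\mathrm H(i\mid y)-(\kappa+o(1))\log n\big).$$
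As $T$ and $\kappa$ were arbitrary, the lemma follows. ∎

Call a finite set $J\subset\mathbb Z$ *spread* if, for every $q\ge1$, each residue class modulo $q$ contains at most $1+2q^{-\eta}|J|$ of its elements.

Let $\mathcal D(K,M)$ be the set of $d\in\mathbb F_p^*$ for which $x_d+dJ_d\subseteq X$ for some $x_d\in\mathbb F_p$ and some spread $J_d\subseteq[M]$ with $K\le|J_d|<2K$.

**Proposition 4.** Let $n^{1/10}\le K\le M\le n^{17}$, and put $f=\min\{1,|\mathcal D(K,M)|/(nM)\}$. Then
$$f\le \frac{n^{1+o(1)}}{MK^2}\qquad\text{and}\qquad f^2\le\frac{n^{1+o(1)}M}{K^5}.$$
Consequently $f^3\le n^{2+o(1)}/K^7$.

Step 3 below adapts the midpoint count of Chen and Korsky [8, Lemma 2.1] for complete integer progressions. Our sets $J_d$ may contain no midpoints, and Step 1 supplies a substitute.

*Proof.* Keep $D=fnM$ elements of $\mathcal D(K,M)$, and fix $x_d,J_d$ for each.

**Step 1: triples with ratios of small height.** Consider the primes $b\in(K/16,K/8]$, of which there are $\Omega(K/\log n)$. For each $b$, at most $K/4$ elements of $J_d$ lie in classes modulo $b$ containing fewer than three elements of $J_d$.

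Call $j\in J_d$ *good* if its class has at least three elements for at least half of these primes. By averaging, at least $K/2$ elements of $J_d$ are good.

For good $j$, let $I_{d,j}$ be the set of $i\ne0$ such that $j$, $j+i$ and some third element $j+i'$ all belong to $J_d$ and are congruent modulo one of these primes. Each such $i$ is divisible by only $O(1)$ of the primes, so
$$|I_{d,j}|=\Omega(K/\log n).$$
The ratio $r=i'/i$ is neither $0$ nor $1$, and has height at most $16M/K$. Since $J_d$ is spread, $I_{d,j}$ satisfies the divisibility hypothesis of Lemma 3.

**Step 2: few repetitions.** For $y\in X$, let $E_y$ be the set of kept $d$ such that $y=x_d+jd$ with $j$ good. This $j$ is unique, and $\sum_y|E_y|\ge DK/2$. Put
$$Y_y=\bigcup_{d\in E_y}dI_{d,j}\subseteq(X-y)\setminus\{0\}.$$
Lemma 3 gives
$$|Y_y|\ge n^{-o(1)}K|E_y|. \tag{2}$$
Summing over $y$ gives $n^2\ge n^{-o(1)}DK^2$, which is the first inequality.

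**Step 3: a double count.** Let $W$ be the number of triples $(d,y,x)$ with $d\in E_y$ and $x-y\in Y_y$. By (2) and Cauchy–Schwarz,
$$W=\sum_y|E_y||Y_y|\ge n^{-1-o(1)}D^2K^3. \tag{3}$$
By Step 1, each such triple has $w=y+r(x-y)\in X$ for one of $O(M^2/K^2)$ rationals $r$. These are different from $0$ and $1$ in $\mathbb F_p$ as well.

Fix $r$, and put $A=(1-r)^{-1}X$ and $A'=r(1-r)^{-1}X$. Since $y=(w-rx)/(1-r)$, at most $\sum_dN_d$ triples use this $r$, where
$$N_d=|\{(v,v')\in A\times A':v-v'\in x_d+d[M]\}|.$$

Split the cycle $0,d,\dots,(p-1)d$ into consecutive blocks of length $M$, the last possibly shorter. Let $\alpha_k$ and $\beta_k$ count the elements of $A-x_d$ and of $A'$ in block $k$. With cyclic indices,
$$N_d\le\sum_k\beta_k(\alpha_k+\alpha_{k+1}+\alpha_{k+2})\le\tfrac32\sum_k(\alpha_k^2+\beta_k^2).$$
Two elements of one block differ by $jd$ with $|j|<M$. For a given pair of distinct elements, this happens for at most $2M$ values of $d$. Hence
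$$\sum_dN_d\le3(Dn+2Mn^2)\le9Mn^2.$$

So $W=O(M^3n^2/K^2)$. Comparing with (3) and substituting $D=fnM$ gives the second inequality. Multiplying the two inequalities gives the last claim. ∎

## 4. Heavy bins concentrate on a progression

For $z\in\mathbb F_p$, let $\langle z\rangle$ be its representative in $(-p/2,p/2)$. Let $s$ be uniform in $\mathbb F_p$.

Call $S\subseteq X$ an *$s$-cluster* if there are integers $t(x)\equiv sx\pmod p$, for $x\in S$, that all lie in an interval of length $p/n$. In that case $t(y)-t(x)=\langle s(y-x)\rangle$. Let $\Lambda(s)$ be the largest size of an $s$-cluster.

For $r\le3$, call $v_1,\dots,v_r\in\mathbb F_p$ *$N$-independent* if no nonzero integer vector $c$ with all $|c_i|\le N/10$ has $\sum c_iv_i=0$. We use two facts.

**(F1)** If all $|\langle sv_i\rangle|\le p/N$, then any such relation implies $\sum c_i\langle sv_i\rangle=0$ in $\mathbb Z$. Indeed, this sum is a multiple of $p$ of absolute value less than $p$.

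**(F2)** If the $v_i$ are $N$-independent, then $\Pr[\text{all }|\langle sv_i\rangle|\le p/N]=O(N^{-r})$.

To prove (F2), put $k=\lfloor N/10\rfloor+1$ and $F(\theta)=k^{-2}|\sum_{j\in[k]}e^{2\pi ij\theta}|^2$. Then $F\ge0$, and $F(\theta)\ge1/2$ when $\|\theta\|\le1/N$. On expanding $\mathbb E\prod_iF(sv_i/p)$, only the constant term $k^{-r}$ survives.

**Proposition 5.** Let $L$ be an integer with $n^{2/7}\le L\le n$. Outside an event of probability $O(n^{1+19\eta}/L^4+1/n)$, the following holds. If $\Lambda(s)\ge2L$, then $s\ne0$, and there are an $s$-cluster $S$ of size $2L$ and an integer arithmetic progression $P_0$ with
$$|P_0|\le n^{11},\qquad |P_0\cap t(S)|\ge Ln^{-4\eta}.$$

Step 4 below applies to triples an idea that Knudsen [5] used for pairs: divide the multiplier by many different primes.

*Proof.* For each $s$ with $\Lambda(s)\ge2L$, fix a cluster $S$ of size $2L$. All later choices are also fixed as functions of $s$.

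**Step 1: few divisors.** Call $s\neq0$ *regular* if, for all distinct $x,y\in X$, the integer $\langle s(y-x)\rangle$ has at most $n^\eta$ positive divisors up to $n^{10}$.

This integer is uniform in $(-p/2,p/2)$. For fixed $r$ we eventually have $p>n^{10r}$, so the $r$-th moment of the number of such divisors is at most
$$\sum_{c_1,\dots,c_r\le n^{10}}\frac{2}{\operatorname{lcm}(c_1,\dots,c_r)}\le\sum_{q\le n^{10r}}\frac{2\tau(q)^r}{q}=n^{o(1)}.$$
Take $r>4/\eta$. Markov's inequality and a union bound show that $s$ is regular with probability $1-O(1/n)$. Assume from now on that it is.

**Step 2: planar coordinates.** For $x_0,x_1,x_2\in S$, not necessarily distinct, define their *span* to be the set of $z\in S$ satisfying
$$c(z-x_0)=c_1(x_1-x_0)+c_2(x_2-x_0)$$
for some integers $1\le c\le n/10$ and $|c_1|,|c_2|\le n/10$.

Suppose every span has fewer than $L$ points. Choosing points one at a time outside the span of the earlier ones gives at least $L^4$ quadruples in $S$ whose three differences $x_i-x_0$ are $n$-independent. By (F2), the expected number of such quadruples in $X$ that form a cluster is $O(n)$. So this case has probability $O(n/L^4)$, and we discard it.

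Otherwise, take a set $S'$ of $L$ points in one span. For $z\in S'$, choose a relation as above and put $\psi(z)=(c_1/c,c_2/c)\in\mathbb Q^2$. Let
$$\mathbf t=(t(x_1)-t(x_0),\ t(x_2)-t(x_0)).$$
By (F1), $t(z)=t(x_0)+\psi(z)\cdot\mathbf t$. Since $t$ is injective, $\psi$ is injective and $\mathbf t\ne0$.

For any $x,y,z\in S'$, the vectors $\psi(y)-\psi(x)$ and $\psi(z)-\psi(x)$ become integer vectors with entries at most $n^3$ in absolute value after multiplication by a common denominator.

**Step 3: the one-dimensional cases.** Put $\mu=n^{3\eta}$. Suppose that one of the following holds:

- (a) $\mathbf t$ is orthogonal to a nonzero integer vector with entries at most $n^6$ in absolute value;
- (b) some line contains at least $L/\mu$ points of $\psi(S')$.

Then there is a set of at least $L/\mu$ points on which every ratio $(t(z)-t(x))/(t(y)-t(x))$, with $x\neq y$, has height at most $n^{10}$. In case (a) take all of $S'$, and in case (b) take the points on the line.

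Fix $x\ne y$ in this set. Each reduced denominator divides $t(y)-t(x)$, so by regularity at most $n^\eta$ denominators occur. For one of them, say $c$, at least $Ln^{-4\eta}$ points $z$ satisfy
$$t(z)=t(x)+j\,\frac{t(y)-t(x)}{c},\qquad j\in\mathbb Z,\ |j|\le n^{10}.$$
This gives the required progression.

**Step 4: the remaining case is rare.** Let $\Omega$ be the set of remaining $s$, for which both (a) and (b) fail. Put
$$B=L/(8\mu),\qquad N=nB,\qquad R=\lceil L/(2\mu^2)\rceil\le B.$$

Fix $s\in\Omega$. Collinearity in $S'$ refers to the images under $\psi$. Call a pair of distinct points *heavy* if its line contains at least $\mu$ points. Since (b) fails, summing the Szemerédi–Trotter bound dyadically over $\mu\le k\le L/\mu$ shows that there are $O(L^2/\mu)$ heavy pairs.

For each prime $b\in(B,2B]$, partition $S'$ by the value of $t$ modulo $b$. There are $\Omega(B/\log n)$ such primes, and by regularity a given pair shares a class for at most $n^\eta$ of them. So, for at least half of these primes, the classes together contain $O(n^\eta\mu L\log n)$ pairs and $O(n^\eta L\log n)$ heavy pairs.

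For such a prime $b$:

- classes of size less than $\mu$ contain at most $2B\mu=L/4$ points;
- classes of size more than $\mu^2$ contain $o(L)$ points, by the bound on pairs;
- collinear classes of size at least $\mu$ contain $o(L)$ points, by the bound on heavy pairs.

Hence at least $R$ classes contain a non-collinear triple. Choose one such triple from each of $R$ classes, and call this family $\mathcal T(s,b)$.

Put $s'=s/b\in\mathbb F_p$. For $(x,y,z)\in\mathcal T(s,b)$ we have $\langle s'(y-x)\rangle=(t(y)-t(x))/b$, and likewise for $z$. Thus
$$|\langle s'(y-x)\rangle|\le p/N,\qquad|\langle s'(z-x)\rangle|\le p/N. \tag{4}$$
Moreover, $y-x$ and $z-x$ are $N$-independent. Otherwise (F1) would give an integer relation between $t(y)-t(x)$ and $t(z)-t(x)$ with coefficients at most $n^2$. By non-collinearity, this would give a nonzero integer vector orthogonal to $\mathbf t$ with entries at most $2n^5$, so (a) would hold.

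Let $Z(s')$ count the triples in $X$ that have $N$-independent differences and satisfy (4). By (F2), for uniform $s'$,
$$\mathbb EZ=O(n^3/N^2)=O(n/B^2). \tag{5}$$

Now fix $s'$, and let $k(s')\le B$ be the number of primes $b$ for which $\mathcal T(bs',b)$ has been defined. We claim that two of these families, for primes $b\ne b'$, share at most one triple.

Suppose they share two. Take $x$ from the first triple and $y$ from the second. These points lie in different classes for both primes. Hence $s'(y-x)/p$ is within $1/N$, modulo $1$, of a non-integer fraction with denominator $b$, and also of one with denominator $b'$. Such fractions are at distance at least $1/(4B^2)>2/N$ modulo $1$. This contradiction proves the claim.

Taking the union of $\min(k(s'),R)$ of the families gives
$$Z(s')\ge\tfrac12R\min(k(s'),R)\ge\frac{k(s')R^2}{2B}.$$
Multiplication by each $b$ permutes $\mathbb F_p$, so $\mathbb Ek$ is at least a constant times $\Pr[s\in\Omega]\,B/\log n$. Together with (5), this gives
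$$\Pr[s\in\Omega]=O\Big(\frac{n\log n}{B^2R^2}\Big)=O\Big(\frac{n\mu^6\log n}{L^4}\Big)=O\Big(\frac{n^{1+19\eta}}{L^4}\Big).\qquad∎$$

## 5. Proof of Theorem 2

Continue to assume (1), and let $L,S,P_0$ be as in Proposition 5.

**Extracting a spread pattern.** Among all finite integer arithmetic progressions $P$, choose one maximizing $|P\cap t(S)|/|P|^\eta$. Comparison with $P_0$ shows that the maximum is at least $Ln^{-15\eta}$. Write
$$P=\{t_0+jg:j\in[M']\},\qquad J=\{j\in[M']:t_0+jg\in t(S)\},$$
with $g>0$. Then $|J|\ge Ln^{-15\eta}$. Since $|J|\le2L$, we also have $M'\le n^{16}$ for large $n$.

Maximality has two further consequences.

- Both endpoints of $P$ lie in $t(S)$, so $g\le2p/(nM')$.
- For $q\le M'$, each class modulo $q$ contains at most $|J|(\lceil M'/q\rceil/M')^\eta\le2q^{-\eta}|J|$ elements of $J$. For $q>M'$ it contains at most one. So $J$ is spread.

Put $d=g/s\in\mathbb F_p^*$. Then $X$ contains a translate of $dJ$. Choose powers of two $K,M$ with $K\le|J|<2K$ and $M/2<M'\le M$. We have shown that
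$$d\in\mathcal D(K,M),\qquad 0<\langle sd\rangle\le\frac{4p}{nM}, \tag{6}$$
where $n^{1/10}\le Ln^{-15\eta}/2\le K\le M\le n^{17}$.

**The tail bound.** For fixed $d\ne0$, the inequality in (6) has probability at most $4/(nM)$. So, for fixed $K$ and $M$, the probability that some $d$ satisfies (6) is at most $4f$, with $f$ as in Proposition 4. There are $O(\log^2n)$ pairs $(K,M)$. Propositions 4 and 5 therefore give, uniformly for $n^{2/7}\le L\le n$,
$$\Pr[\Lambda\ge2L]\le n^{35\eta+o(1)}\Big(\frac{n^2}{L^7}\Big)^{1/3}+O\Big(\frac{n^{1+19\eta}}{L^4}+\frac1n\Big).$$
Summing over $L$ gives $\mathbb E\Lambda\le n^{2/7+35\eta+o(1)}$. Since $\eta$ is arbitrary, $\mathbb E\Lambda\le n^{2/7+o(1)}$ along every sequence satisfying (1).

It follows that for every $\varepsilon>0$ there is $C$ such that
$$\mathbb E\Lambda\le Cn^{2/7+\varepsilon}\qquad\text{whenever }p\ge n^C. \tag{7}$$
Indeed, counterexamples for $C=1,2,\dots$ would form a sequence satisfying (1), because $\Lambda\le n$ forces $n\ge C$.

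**Part 1.** If $h_{a,b}(x)=i$, then $ax+b\equiv i+nj\pmod p$ with $0\le j<p/n$. So every bin is an $(a/n)$-cluster. Since $a/n$ is uniform in $\mathbb F_p$, (7) applies.

**Parts 2 and 3.** Let $X$ be a set of $n$ integers in an interval of length $u$. Let $\lambda(\theta)$ be the largest number of $x\in X$ for which $\theta x$ lies in one closed arc of length $1/n$. This is unchanged by translating $X$, so assume $X\subseteq[u]$. Then $\lambda(s/p)=\Lambda(s)$ for every prime $p>u$.

If $p\ge nu$ and $|\theta-s/p|\le1/(2p)$, then $|\theta x-sx/p|\le1/(2n)$ for every key. Hence $\lambda(\theta)$ and $\lambda(s/p)$ are within a factor of two of each other. Averaging,
$$\tfrac12\,\mathbb E\Lambda\le\int_0^1\lambda(\theta)\,d\theta\le2\,\mathbb E\Lambda\qquad(p\ge nu). \tag{8}$$

Apply (7) and the right side of (8) with one sufficiently large prime. This bounds $\int\lambda$ by $2Cn^{2/7+\varepsilon}$ and proves Part 3. The left side of (8) then bounds $\mathbb E\Lambda$ for every prime $p\ge nu$, which proves Part 2 after enlarging $C$. ∎
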